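\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\newtheorem{claim}[thm]{Claim}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newenvironment{claimproof}{\par\noindent\emph{Proof:} }{\hfill$\blacksquare_{Claim}$\bigskip}

\DeclareMathOperator{\tp}{tp}
\DeclareMathOperator{\acl}{acl}
\DeclareMathOperator{\dcl}{dcl}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Aut}{Aut}
\def\Ind#1#2{#1\setbox0=\hbox{$#1x$}\kern\wd0\hbox to 0pt{\hss$#1\mid$\hss}\lower.9\ht0\hbox to 0pt{\hss$#1\smile$\hss}\kern\wd0}
\def\ind{\mathop{\mathpalette\Ind{}}}

\title{Dependent $\omega$-categorical superrosy structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

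\begin{document}
\maketitle

\begin{abstract}
We prove that every $\omega$-categorical dependent superrosy structure has finite \th-rank, is modular, and is coordinatized by a set of \th-rank 1. Its theory is quasi-finitely axiomatizable in a finite language, and is finitely axiomatizable exactly when no strongly minimal set is interpretable.

In particular there are only countably many such structures up to interdefinability. This confirms a conjecture of Onshuus and Simon, who treated the finitely homogeneous case.
\end{abstract}

\section{Introduction}

Cherlin, Harrington and Lachlan \cite{CHL} proved that an infinite $\omega$-categorical superstable structure has finite rank, is modular, is coordinatized by a set of rank 1, and is not finitely axiomatizable. Hrushovski \cite{Hr}, extending work of Ahlbrandt and Ziegler \cite{AZ}, showed that a totally categorical theory is nevertheless \emph{quasi-finitely axiomatizable}: in a suitable finite language, one sentence together with axioms of infinity suffices. Cherlin and Hrushovski \cite{CH} carried this over to smoothly approximable structures.

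Simon \cite{Si} classified the primitive unstable $\omega$-categorical dependent structures of \th-rank 1, and conjectured that coordinatization and quasi-finite axiomatizability hold in higher rank. Onshuus and Simon \cite{OS} proved coordinatization, modularity and countability for dependent rosy structures that are homogeneous in a finite relational language. They conjectured that the theory extends to all $\omega$-categorical dependent superrosy structures, and in particular that these are quasi-finitely axiomatizable. Finite homogeneity gives them finiteness of the rank and excludes vector spaces. It plays a similar role in the work of Baldwin, Freitag and Mutchnik \cite{BFM} on simple theories.

We prove the conjecture. The first theorem is proved in Section \ref{sec:rank}.

\begin{thm*}[Coordinatization]
Let $M$ be $\omega$-categorical, dependent and superrosy. Then $M$ has finite \th-rank. There is a $\emptyset$-definable set $X\subseteq M^{eq}$ of \th-rank 1 such that $\acl(a)$ contains a non-algebraic element of $X$ for each non-algebraic $a\in M$. Moreover $M$ is modular: any $a,b\in M^{eq}$ are \th-independent over $\acl^{eq}(a)\cap\acl^{eq}(b)$.
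\end{thm*}

The second is proved in Section \ref{sec:qfa}. A \emph{dimension scheme} is the list of sentences saying that all members of a given $\emptyset$-definable family of strongly minimal sets in $M^{eq}$ are infinite.

\begin{thm*}[Quasi-finite axiomatizability]
Let $M$ be $\omega$-categorical, dependent and superrosy. Then $M$ is interdefinable with a structure in a finite relational language whose theory is axiomatized by one sentence and finitely many dimension schemes. This theory is finitely axiomatizable if and only if $M^{eq}$ contains no strongly minimal set. There are only countably many such $M$ up to interdefinability.
\end{thm*}

A finitely homogeneous rosy structure has finite rank \cite[Section 3]{OS}, so these theorems contain the coordinatization, modularity and countability results of \cite{OS}. We cannot weaken ``superrosy'' to ``rosy'', since Hrushovski's stable $\omega$-categorical pseudoplane is not modular (see \cite{Wa}). We cannot drop dependence, since Henson's continuum many homogeneous digraphs \cite{He} have \th-rank 1 \cite{Co}. We do not address distal expansions, or finitely homogeneous dependent structures that are not rosy.

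The main obstacle to the method of \cite{AZ,Hr} is that finite sets with two linear orders are not well-quasi-ordered. We replace their enumerations by exhaustions with finite lexicographic grids, which are well-quasi-ordered. A related phenomenon was noticed by Bodirsky, Bodor and Marimon \cite{BBM}: the generic permutation is the model companion of a structure interpretable in $(\mathbb Q,<)$. Section \ref{sec:geometry} adapts Simon's gluing of orders and his analysis of local equivalence relations \cite{Si}. We give proofs because, in higher rank, the cuts of a rank 1 order need not have rank 1.

\section{Preliminaries}

Throughout, $M$ is countably infinite, $\omega$-categorical, dependent and superrosy, and we work in $M^{eq}$. An object whose stabilizer in $\Aut(M)$ is open is treated as an imaginary. A set is \emph{closed} if it is the algebraic closure of a finite tuple. Over a closed set each sort has finitely many types, all isolated. Elementary bijections between closed sets extend to automorphisms.

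\subsection{Rosiness}

We write $\rk$ for \th-rank and $\ind$ for \th-independence, and use their standard properties \cite{On}, \cite[Section 2.4]{Si}. Independence is symmetric and transitive, satisfies extension, and amounts to preservation of rank. Rank 0 means algebraic. We have $\rk(ab/A)=\rk(a/Ab)+\rk(b/A)$ when both summands are finite. Finally, $\rk(b/A)\geq n+1$ if and only if there are $a\supseteq A$ and $d\in\acl(ab)\setminus\acl(a)$ with $\rk(b/ad)\geq n$.

We often use the following consequence. If $c\ind_A b$, then an algebraic dependence over $Ac$ between elements of $\acl(Ab)$ already holds over $A$.

\begin{lemma}\label{finlat}
If $A$ is closed and $\rk(b/A)$ is finite, there are finitely many algebraically closed sets between $A$ and $\acl(Ab)$.
\end{lemma}
\begin{proof}
Such a set $C$ is closed, by finiteness of the rank. It equals $\acl(Ab)\cap\acl(Ab')$ where $b'\equiv_Cb$ and $b'\ind_Cb$, so it is determined by $\tp(b'/\acl(Ab))$.
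\end{proof}

\begin{fact}[\cite{On,EO}]\label{stableformula}
Let $\psi(x;y)$ be a stable formula over a closed set $A$. If $b\equiv_Ab'$ and both are independent from $c$ over $A$, then $\psi(b;c)\leftrightarrow\psi(b';c)$.
\end{fact}

\subsection{Stable sets of rank 1}

A definable set is \emph{stable} if no formula $\phi(x;y)$ has the order property with $x$ ranging over it. Stable sets are stably embedded, and independence of their tuples is ordinary non-forking. The following is the classical theory of $\omega$-categorical strongly minimal sets; see \cite{CHL}, \cite{Hr} and \cite[Chapter 2]{Pi}.

\begin{fact}\label{geom}
Let $A\subseteq C$ be closed.
\begin{enumerate}
\item A stable type of rank 1 over $A$ is strongly minimal. Its quotient by interalgebraicity over $A$, with the structure induced over $A$, is a pure set, a projective space $\mathbb P(V)$ or an affine space over $V$, where $V$ is a pure vector space over a finite field. We call this quotient a \emph{geometry over $A$}, and call it \emph{modular} in the first two cases. In the third case $\mathbb P(V)$ is a modular geometry over $A$ which is non-orthogonal to it.
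\item Let $J$ be a modular geometry over $A$. An injection $J\to J$ fixing $J\cap C$ pointwise (induced by a linear map, in the projective case) is elementary over $C$. If $J'$ is a modular geometry over a closed subset of $C$ and is non-orthogonal to $J$, then each element of $J\setminus C$ is interalgebraic over $C$ with an element of $J'$.
\item If an affine geometry over $A$ is disjoint from $C$, none of its elements is interalgebraic over $C$ with an element of a modular geometry over a closed subset of $C$.
\item If $\tp(d/A)$ has finite Morley rank, then $d$ is independent from $C$ over $\acl(Ad)\cap C$.
\item A modular geometry has a finite language in which its theory is axiomatized by one sentence and the axioms of infinity.
\end{enumerate}
\end{fact}

\subsection{Minimal orders and germs}

For a definable dense linear or circular order $V$, let $\overline V\supseteq V$ be the set of its definable cuts. An $a$-definable dense order $V$ is \emph{minimal over $a$} if:
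\begin{itemize}
\item every non-empty $a$-definable subset is dense (in the circular case: no element of $\overline V$ is algebraic over $a$);
\item no definable convex equivalence relation on $V$ has infinitely many infinite classes.
\end{itemize}
A \emph{chart over $a$} is a linear order minimal over $a$. A linearly ordered complete type of rank 1 is a chart. A chart over $a$ stays minimal if we add an $a$-definable set of cuts to it. Only finitely many of its cuts are algebraic over a given $ab$. They lie in $\dcl(ab)$, and the intervals they determine are charts over $ab$ (see \cite[Section 3]{Si}).

A map between completions is called definable if it is invariant over a finite set. Two orders are \emph{independent} if there is no definable monotone bijection between intervals of their completions.

\begin{fact}[\cite{Si}, Lemmas 3.18 and 3.20, Proposition 3.34, Corollary 4.15; see also \cite{OS}]\label{orders}
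\leavevmode
\begin{enumerate}
\item Disjoint intervals of a chart are independent.
\item Two charts over $a$ are independent unless there is an $a$-definable monotone bijection between their completions.
\item Take a tuple of distinct elements from finitely many pairwise independent linear or circular orders, all minimal over $a$. Its conjugates over $a$ are dense in the set of tuples having the same linear or cyclic order type in each of these orders.
\end{enumerate}
\end{fact}

A definable set $X$ has \emph{op-dimension at least $m$} if there are formulas $\phi_i(x;y_i)$ and parameters $b_{i,k}$, for $i<m$ and $k<\omega$, such that for each $\eta\colon m\to\omega$ some $a\in X$ satisfies $\phi_i(a;b_{i,k})\Leftrightarrow\eta(i)<k$ for all $i,k$. An unstable set has op-dimension at least 1.

\begin{fact}[\cite{Si1}]\label{opdim}
If $X$ has op-dimension at least $m$, then over some finite set there is an infinite complete type $D\subseteq X$ with $m$ definable linear quasi-orders, into which every finite set with $m$ linear orders embeds.
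\end{fact}

\begin{defi}
Consider pairs $(V,p)$ with $V$ a chart and $p\in\overline V$. Two pairs are equivalent if a definable monotone bijection between open intervals of the completions takes one cut to the other. The class $[p]$ is a \emph{germ}. We write $W$ for the set of all germs.
\end{defi}

If $V$ is a chart over $a$, then $[p]$ is an imaginary in $\dcl(ap)$. By Fact \ref{orders}(1), $p\mapsto[p]$ is injective on $\overline V$. Hence $p\in\dcl(a[p])$ and $[p]\notin\acl(a)$. By (2), two charts over the same set which share a germ have the same germs, in the same or the opposite order. So by (3), a tuple of cuts with distinct germs, taken from charts over $a$, has its $a$-conjugates dense in a neighbourhood of itself.

\section{Finiteness of the rank}\label{sec:rank}

We first treat types of finite rank. All statements remain true after naming finitely many parameters.

\subsection{Coordinatization}

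The first lemma is a variant of \cite[Proposition 6.1]{Si}.

\begin{lemma}\label{germalg}
Let $V$ be a chart over $a$, let $a\ind b$, and let $p\in\overline V\cap\acl(ab)$. Then $[p]\in\acl(b)$.
\end{lemma}
\begin{proof}
Write $p=f(a,b)$ with $f$ definable, and suppose $[p]\notin\acl(b)$. Take realizations $(a_i,p_i)_{i\leq N}$ of $\tp(ap/b)$ independent over $b$. The germs $[p_i]$ are distinct. Since $b\ind\bar a$, no $p_i$ is algebraic over $\bar a$, so each lies in a chart over $\bar a$. Thus the conjugates of $\bar p$ over $\bar a$ are dense near $\bar p$. Choose $c_i$ close to $p_i$ in its chart. For each $S\subseteq\{1,\dots,N\}$ there is $b_S\equiv_{\bar a}b$ with $f(a_i,b_S)<c_i$ exactly when $i\in S$. As $N$ is arbitrary, this contradicts dependence.
\end{proof}

In the stable case we need a substitute for canonical bases. Suppose that
\begin{equation}\label{setup}
\rk(b)=n<\omega,\qquad a\ind b,\qquad d\in\acl(ab),\qquad \rk(d/a)=1.
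\end{equation}
Call two realizations $(a_1,d_1),(a_2,d_2)$ of $\tp(ad/b)$ \emph{parallel} if they are independent over $b$ and $d_1,d_2$ are interalgebraic over $a_1a_2$.

\begin{lemma}\label{descent}
If two realizations are parallel, then $d$ is interalgebraic over $a$ with some $\beta\in\acl(b)$.
\end{lemma}
\begin{proof}
Parallelism is transitive on triples that are independent over $b$. Consider a chain $u_0,\dots,u_k$ of realizations, consecutive ones parallel, with $u_0\ind_bu_k$. Choose $u$ parallel to $u_0$ and independent from the chain over $b$. Inductively $u$ is parallel to each $u_i$, so $u_0$ and $u_k$ are parallel. Thus the equivalence relation generated by parallelism agrees with it on independent pairs. Each class contains an independent pair, so it is algebraic over $b$. After adding the class of $(a,d)$ to $b$, any two realizations independent over $b$ are parallel.

Let $t=\tp(abd)$. Put $b'\sim b''$ if there is $(a',d')$ with $a'\ind b'b''$ such that $a'b'd'$ and $a'b''d'$ both realize $t$. Let $\beta$ be the class of $b$ for the equivalence relation generated by $\sim$.

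We show that $d\in\acl(a\beta)$. Take $b'\equiv_\beta b$ with $b'\ind_\beta ab$. Then $a\ind bb'$, so there is a chain $b=b_0\sim\dots\sim b_k=b'$ independent from $a$. Choose witnesses $(a_i,d_i)$ for $b_{i-1}\sim b_i$ successively, each independent from everything chosen before over $b_{i-1}b_i$. Then $a,a_1,\dots,a_k$ and the chain are independent. So $(a,d),(a_1,d_1)$ are parallel over $b_0$, and $(a_i,d_i),(a_{i+1},d_{i+1})$ are parallel over $b_i$. Hence $d\in\acl(a\bar ad_k)\subseteq\acl(a\bar ab')$. Since $\bar a\ind abb'$, we get $d\in\acl(ab')$. Finally $b\ind_{a\beta}b'$ gives $d\in\acl(a\beta)$.

It remains to show that $\rk(\beta)\leq1$. Take $2n+1$ realizations $(a_i,d_i)$ independent over $b$. Then $\rk(b/\bar a\bar d)=n-1$. Let $b'$ be an independent copy of $b$ over $\bar a\bar d$. The $a_i$ are independent and $\rk(bb')\leq2n$, so $a_i\ind bb'$ for some $i$. Therefore $b\sim b'$. It follows that $\rk(b'/\beta)\geq\rk(b'/b)\geq n-1$, as required.
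\end{proof}

\begin{prop}\label{key}
Under \eqref{setup}, $d$ is interalgebraic over $a$ with some $\beta\in\acl(b)$. If $\tp(d/a)$ is unstable, $\beta$ can be taken to be a germ.
\end{prop}
\begin{proof}
Suppose $\tp(d/a)$ is unstable. By Fact \ref{opdim}, over some $a'\supseteq a$ it has a non-algebraic extension with a linear quasi-order whose quotient $V$ is infinite. We may assume that $d$ realizes this extension and that $a'\ind_{ad}b$, so that $a'\ind_ab$. The image $p$ of $d$ in the chart $V$ is interalgebraic with $d$ over $a'$. By Lemma \ref{germalg}, $\beta=[p]$ lies in $\acl(b)$. It is interalgebraic with $d$ over $a'$, hence over $a$.

Suppose $\tp(d/a)$ is stable. Take realizations $(a_i,d_i)_{i\geq1}$ independent over $b$. The ranks $\rk(d_{\leq j}/a_{\leq j})$ are non-decreasing and at most $n$, so they are constant from some $r$ on. Put $A=\acl(a_{\leq r})$ and $\bar d=d_{\leq r}$. For $j>r$ we then have $d_j\in\acl(Aa_j\bar d)\setminus\acl(Aa_j)$. By Fact \ref{geom}(4), the set
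\[C_j=\acl(A\bar d)\cap\acl(Aa_jd_j)\]
has rank 1 over $A$. It is therefore interalgebraic with $d_j$ over $Aa_j$. By Lemma \ref{finlat}, $C_j=C_l$ for some $j\neq l$. Then $d_j,d_l$ are interalgebraic over $Aa_ja_l$, hence over $a_ja_l$, and Lemma \ref{descent} applies.
\end{proof}

\begin{cor}\label{modular}
Let $b,c$ have finite rank. Then $b$ is interalgebraic with a tuple $(b_1,\dots,b_n)$ such that $\rk(b_i/b_{<i})=1$ for all $i$. Moreover $b$ and $c$ are independent over $\acl(b)\cap\acl(c)$.
\end{cor}
\begin{proof}
Let $\rk(b)=n\geq1$, and choose $a$ and $d\in\acl(ab)\setminus\acl(a)$ with $\rk(b/ad)\geq n-1$. Additivity gives \eqref{setup}. So $\acl(b)$ contains an element $b_1$ of rank 1, and we continue over $b_1$.

For the second assertion, name $\acl(b)\cap\acl(c)$ and suppose that $b,c$ are dependent. Let $i$ be least with $b_i\in\acl(b_{<i}c)$. Then $b_{<i}\ind c$. By Proposition \ref{key}, $b_i$ is interalgebraic over $b_{<i}$ with an element of $\acl(c)$. This element is non-algebraic and lies in $\acl(b)\cap\acl(c)$, a contradiction.
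\end{proof}

\subsection{Excluding infinite rank}

\begin{thm}\label{finrank}
The structure $M$ has finite rank.
\end{thm}
\begin{proof}
Otherwise, after naming finitely many parameters, there is a type $p$ of rank exactly $\omega$. Let $\cl(A)$ be the set of realizations of $p$ having finite rank over $A$, that is, forking with $A$. By additivity and symmetry, $\cl$ is a pregeometry on $p$.

A \emph{flat} is the closure of a finite subset of $p$. It is definable, and we identify it with its code. Each element of a flat has finite rank over the flat, since we may choose a spanning tuple independent from that element over the code. In particular the quotient of $p$ by the relation $b'\in\cl(b)$ has rank $\omega$. Passing to this quotient, we may assume $\cl(b)=\{b\}$.

Consider a Morley sequence $(b_i)$ over a closed set $A$ in a non-algebraic forking extension of $p$. It is not independent over $\emptyset$, for otherwise $A$ would fork with $b_i$ over $b_{<i}$ for every $i$. So for some $k\geq2$, any $k$ terms are independent and span the same flat $F$. Choose the extension and the sequence with $k$ minimal.

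Put $w=b_1\dots b_{k-1}$, $z=b_k$ and $H=\cl(w)$. The sequence is indiscernible over $F$, so $z\notin\acl(Fw)$ and $H\notin\acl(F)$. Take $F_0\equiv_wF$ with $F_0\ind_wz$. Then $z\ind wF_0$, so $z\notin F_0$ and $F\cap F_0=H$. Let $\Pi$ be the flat spanned by $F_0$ and $z$, or equivalently by $F_0$ and $F$. Put $C=(F_0,\Pi)$. Both $z$ and $F$ have finite rank over $C$. Furthermore:
\begin{itemize}
\item $z\notin\acl(CF)=\acl(F_0F)$, because $z\ind_{wF}F_0$;
\item $F\notin\acl(Cz)=\acl(F_0z)$. Otherwise $H\in\acl(F_0z)$, and $z\ind_{F_0}w$ gives $H\in\acl(F_0)$, although $F_0H\equiv FH$.
\end{itemize}

Let $D=\acl(Cz)\cap\acl(CF)$. By Corollary \ref{modular}, $z\ind_DF$. Hence a Morley sequence $(z_i)$ in $\tp(z/\acl(CF))$ is independent from $F$ over $D$. This type is a non-algebraic forking extension of $p$, so by minimality of $k$ the elements $z_1,\dots,z_k$ span $F$. Thus $F\in D$, contradicting the second point.
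\end{proof}

Together with Corollary \ref{modular}, applied to each of the finitely many 1-types, this proves the Coordinatization Theorem.

\section{The geometry of a dependent structure of finite rank}\label{sec:geometry}

\subsection{Curves}

We identify the completion of a chart with its set of germs.

\begin{lemma}\label{trivial}
\leavevmode
\begin{enumerate}
\item If $V$ is a chart over $a$ and $p\in\overline V\cap\acl(ab)$, then $[p]\in\acl(b)$.
\item (Triviality.) A germ in $\acl(bc)$ lies in $\acl(b)$ or in $\acl(c)$.
\item If a germ $\gamma$ is not in $\acl(c)$, its conjugates over $c$ are dense near $\gamma$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), apply Lemma \ref{germalg} over $\acl(a)\cap\acl(b)$, using modularity. By (1), a germ of $V$ outside $\acl(b)$ lies in a subinterval of $V$ which is a chart over $ab$. This gives (3). Applying (1) to that subinterval gives (2).
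\end{proof}

\begin{lemma}\label{continue}
Let two charts $V,V'$ share a germ $\delta$, and orient them to agree near $\delta$. Then one of the two final segments $[\delta,+\infty)$ is an initial segment of the other.
\end{lemma}
\begin{proof}
Let the charts be over $a$ and $a'$. By triviality $\delta\notin\acl(aa')$. Let $U\subseteq\overline V$ and $U'\subseteq\overline{V'}$ be the maximal intervals around $\delta$ with no germ in $\acl(aa')$. They are completions of charts over $aa'$ and share a germ, so $U=U'$.

Suppose they have right endpoints $p\in\overline V$ and $p'\in\overline{V'}$. Then $[p]\in\acl(a')$ by Lemma \ref{trivial}(1). An automorphism fixing $a'$, $[p]$ and the two sides of $[p]$ fixes $p'$, since the left neighbourhoods of $[p]$ and $p'$ eventually agree. So $p'\in\acl(a')$, contradicting minimality.
\end{proof}

A \emph{curve} is a class of the equivalence relation on $W$ generated by lying in a common chart. The charts give each curve $\Gamma$ a linear or circular order, unique up to reversal, as in the classification of 1-manifolds. Here is the argument.

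Starting from a germ and a direction, form paths by concatenating finitely many closed intervals of charts. By Lemma \ref{continue}, of two such paths one is an initial segment of the other. Their union, taken in both directions, is a linear order $L$ with a surjection $\pi\colon L\to\Gamma$. Every bounded interval of $L$ is covered by finitely many overlapping charts. If $\pi(s)=\pi(t)$ with $s<t$, uniqueness of continuation gives a monotone permutation of $L$ which preserves $\pi$ and takes $s$ to $t$. It is increasing, since otherwise it would fix a cut inside a chart, and $\pi$ is injective on charts. Each bounded interval meets a fibre of $\pi$ in a finite set. So either $\pi$ is injective and $\Gamma$ is a \emph{line}, or $\pi$ is periodic and $\Gamma$ is a \emph{circle}.

A curve is an imaginary, definable over each of its germs and over the parameters of each of its charts. In particular no germ of $\Gamma$ is algebraic over $\Gamma$. A closed set containing $\Gamma$ also contains its two orientations. A Dedekind cut of $\Gamma$ which is invariant over a finite set lies inside a chart, so it is a germ.

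\begin{lemma}[Density]\label{density}
Let $A$ be closed. A curve in $A$ has finitely many germs in $A$. If $\bar\delta$ is a tuple of distinct germs outside $A$, lying on curves in $A$, then its conjugates over $A$ are dense in the set of tuples with the same linear or cyclic order type over $A\cap W$.
\end{lemma}
\begin{proof}
Let $I$ be an open interval of a curve $\Gamma$, or all of $\Gamma$, containing no germ of $\acl(c)$. A $c$-invariant set of germs which meets $I$ is dense in $I$. Otherwise some maximal interval missing it has an endpoint $\gamma\in I$. The conjugates of $\gamma$ lie in the closure of the set, contradicting Lemma \ref{trivial}(3).

Taking $c=\Gamma$, we see that $\Gamma$ has a dense subset definable over $\Gamma$. This set has finitely many $A$-definable subsets, so $A\cap\Gamma$ is finite.

Now let $I$ be a component of $\Gamma\setminus A$ containing some $\delta_i$, and consider the union of the $A$-orbits of the $\delta_i\in I$. By the first paragraph its non-empty $A$-definable subsets are dense in $I$. For a definable convex equivalence relation on it, the endpoints of infinite classes are algebraic over the parameters, by Lemma \ref{trivial}(3). So there are finitely many such classes. This union is therefore a minimal order over a finite part of $A$. Different components share no germ, so they give independent orders. Apply Fact \ref{orders}(3).
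\end{proof}

By triviality and Lemma \ref{finlat}, for each germ $\delta$ the set $\acl(\delta)$ has a largest proper closed subset $e(\delta)$. It contains the curve of $\delta$, and $\rk(\delta/e(\delta))=1$ by Corollary \ref{modular}. The \emph{point} of $\delta$ is the set $x$ of germs interalgebraic with $\delta$. Its \emph{base} is $e(x)=e(\delta)$. We write $P$ for the set of points.

By modularity, a point $x$ has rank 1 over a closed set $A$ exactly when $e(x)\subseteq A$ and $x\notin A$. In that case the germs in $\acl(Ax)\setminus A$ are precisely those of $x$, and they lie on curves in $A$.

\begin{lemma}\label{points}
Each point is a finite set, and $W$ and $P$ are $\emptyset$-definable. A type of rank 1 over $A$ is unstable if and only if it is interalgebraic over $A$ with a point. If $u$ is a tuple from stable $A$-definable sets, every germ of $\acl(Au)$ lies in $\acl(A)$.
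\end{lemma}
\begin{proof}
Let $\delta_1,\dots,\delta_k$ be distinct germs interalgebraic with $\delta$. Let $\delta'$ be an independent copy of $\delta$ over $e(\delta)$, and put $A=\acl(\delta')$. The curves of the $\delta_i$ all meet $A$, so they carry $A$-invariant linear orders. Hence $\delta_i=h_i(\delta)$ for $A$-definable functions $h_i$. By density, we can choose $\delta''\equiv_A\delta$ with each $h_i(\delta'')$ on a prescribed side of $\delta_i$. Thus $2^k$ is bounded by the number of 2-types over $A$ in the sort of $\delta$.

By triviality each germ is algebraic over a single element of $M$. Lemma \ref{finlat} now shows that $W$ has finitely many orbits.

A germ outside $\acl(A)$ is not algebraic over $A$ together with its curve. So it has infinitely many conjugates on that curve, and its type over $A$ is unstable. With Proposition \ref{key}, this gives the remaining assertions.
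\end{proof}

\subsection{Canonical geometries}

Call a modular geometry $J$ over a closed set $e$ \emph{canonical} if $\rk(e)$ is least among modular geometries non-orthogonal to $J$. We then identify each $z\in J$ with the closed set $\acl(ez)$, and call $e$ the \emph{base} of $J$.

\begin{lemma}\label{canonical}
Let $J$ be canonical with base $e$.
\begin{enumerate}
\item For $z\in J$, every proper closed subset of $\acl(z)$ is contained in $e$.
\item If a modular geometry $J'$ over $e'$ is non-orthogonal to $J$, then $e\subseteq e'$ and $J'\subseteq\acl(e'J)$. If $J'$ is canonical too, then $J'=J$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $D\subseteq\acl(z)$ be closed and not contained in $e$. Then $D$ is interalgebraic with $z$ over $e$, and is independent from $e$ over $D\cap e$. So $\tp(D/D\cap e)$ has rank 1. It is stable by Lemma \ref{points}, and non-orthogonal to $J$. By minimality $D\cap e=e$, so $D=\acl(z)$.

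(2) Take $z\in J$ and $z'\in J'$ outside $\acl(ee')$ and interalgebraic over it. By modularity, $\acl(z)\cap\acl(e'z')$ is not contained in $e$. By (1), $z\in\acl(e'z')$. Hence $e\subseteq\acl(e'z')\cap\acl(ee')=e'$. The rest follows from Fact \ref{geom}(2).
\end{proof}

Thus each strongly minimal set is non-orthogonal to exactly one canonical geometry, and distinct canonical geometries are disjoint and orthogonal.

\subsection{Sheets}

In each circle choose a \emph{gap}, that is, a Dedekind cut which is not a germ. Cutting there makes each oriented curve a dense linear order without endpoints. We denote this family of orders by $\prec$. From now on, order types and intervals refer to $\prec$.

Fix a point $x$ with $m$ germs and base $e$. Let $q=\tp(x/e)$, and let $\tau$ be the order type of its germs over $e\cap W$. A \emph{box} is a tuple $Z$ of $m$ bounded open intervals, arranged according to $\tau$, whose closures are disjoint from each other and from $e$. Let $q(Z)$ be the set of realizations of $q$ with a germ in each interval of $Z$.

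\begin{prop}\label{sheets}
The realizations of $q$ of order type $\tau$ have a canonical partition into finitely many \emph{sheets}, such that:
\begin{enumerate}
\item each sheet meets $q(Z)$ for every box $Z$;
\item if $C\supseteq e$ is closed, then two points of one sheet which lie outside $C$ and have the same order type over $C\cap W$ have the same type over $C$.
\end{enumerate}
\end{prop}
\begin{proof}
Say that a closed $C\supseteq e$ \emph{avoids} $Z$ if it has no germ in the intervals of $Z$. By triviality these sets form a directed family. By density, a type over such a $C$ which meets $q(Z)$ is dense in $Z$, meaning that it meets $q(Z')$ for each box $Z'\subseteq Z$. Put $y\sim_Zy'$ if $y,y'\in q(Z)$ have the same type over every closed set avoiding $Z$.

\begin{claim}
The relation $\sim_Z$ has finitely many classes, each dense in $Z$.
\end{claim}
\begin{claimproof}
First, $q$ has op-dimension at most $m$. Otherwise Fact \ref{opdim} gives a complete type $D\subseteq q$ with $m+1$ quasi-orders, whose quotients are charts. For $y\in D$, the germs of its $m+1$ images are germs of the point $y$, by Lemma \ref{trivial}(1). Two of them coincide, and by transitivity the same two coincide for every $y$. The corresponding quasi-orders are then equal or opposite, a contradiction.

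Let $A$ be the closed set generated by $e$ and the endpoints of $Z$. Fix a formula $\phi(y;c)$. The set $Y$ of those $c$ for which $\acl(ec)$ avoids $Z$ is $A$-definable. The restriction of $\phi$ to $q(Z)\times Y$ is stable. Indeed, each non-empty Boolean combination of its instances is dense in $Z$. So the order property for $\phi$, together with the positions of the $m$ germs, would give op-dimension $m+1$.

By triviality, any $y\in q(Z)\setminus A$ is independent from any $c\in Y$ over $A$. By Fact \ref{stableformula}, the $\sim_Z$-class of $y$ depends only on $\tp(y/A)$. So there are finitely many classes. A single closed set avoiding $Z$ separates them all, hence they are dense.
\end{claimproof}

Let $F(Z)$ be the set of classes. If $Z'\subseteq Z$, inclusion induces a surjection $F(Z')\to F(Z)$. By density applied to the endpoints, $Z'$ contains a conjugate of $Z$ over $e$. So $|F(Z)|\geq|F(Z')|$, and the surjection is a bijection.

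These bijections have no monodromy. To see this, orient the curves and take finitely many boxes. Choose a box $Z^*$ whose intervals lie to the right of all theirs, within each interval determined by $e\cap W$. Move the coordinates of each given box $Z$ one at a time, from right to left. To move a coordinate, first replace its interval by the convex hull with the corresponding interval of $Z^*$, and then by that interval itself. Every stage is a box, and the construction is monotone in $Z$. It therefore gives bijections $F(Z)\to F(Z^*)$ which commute with all inclusions among the given boxes.

Consequently the equivalence relation generated by all the $\sim_Z$ restricts to $\sim_Z$ on each $q(Z)$, and each of its classes meets every $q(Z)$. These classes are the sheets. For (2), the same moves connect the two points through boxes avoided by $C$. In each of these boxes the sheet has a single type over $C$.
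\end{proof}

Write $\sigma(x)$ for the sheet of $x$. A sheet is \emph{over $A$} if the base of its points is contained in $A$. There are finitely many sheets over each closed set.

Let $M^\prec$ be the expansion of $M^{eq}$ by $\prec$, and let $G=\Aut(M^\prec)$. Let $G_A$ be the subgroup fixing $A$ pointwise and fixing each sheet over $A$. Unless we say otherwise, closure, rank and types still refer to $M$.

\begin{prop}\label{hom}
\leavevmode
\begin{enumerate}
\item An elementary bijection between closed sets which preserves $\prec$ extends to an element of $G$. Any two choices of gaps are conjugate under $\Aut(M)$.
\item Let $A$ be closed and let $\bar\delta$ be distinct germs outside $A$ on curves in $A$. The $G_A$-orbit of $\bar\delta$ is dense in the set of tuples with the same order type over $A\cap W$.
\item Let $\bar x,\bar x'$ be tuples of distinct points of rank 1 over a closed set $A$. If $\sigma(x_i)=\sigma(x_i')$ for all $i$, and their germs have the same order type over $A\cap W$, then they are conjugate under $G_A$.
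\end{enumerate}
\end{prop}
\begin{proof}
Let $f\colon A\to A'$ be elementary and order-preserving, possibly with respect to two different choices of gaps. Let $C\supseteq A$ be closed of rank 1 over $A$. The germs of $C\setminus A$ lie on curves in $A$. By density, $f$ extends to $C$ so as to send these germs into any prescribed intervals of the correct order type. Every closed extension is a finite sequence of such steps. Back-and-forth now gives (1). It also gives (2) for the pointwise stabilizer of $A$ in $G$.

To fix the sheets, first choose a representative of each sheet over $A$. By Proposition \ref{sheets}(1), we can place its germs to the right of all the finitely many germs and bounded intervals under consideration, within the intervals determined by its base. Adding these representatives to $A$ preserves the hypotheses on order types. This proves (2).

For (3), add representatives in the same way. Proposition \ref{sheets}(2) gives an elementary map over the enlarged set taking $x_1$ to $x_1'$. Each curve involved now contains a fixed germ, so this map preserves $\prec$, and it extends to $G$ by (1). Add $x_1'$ to the base and repeat.
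\end{proof}

In particular $M^\prec$ is $\omega$-categorical, and sheets are imaginaries of $M^\prec$, algebraic over their bases. Stable sets contribute no germs. So an elementary map which fixes a closed set $A$ and moves only a tuple from stable $A$-definable sets is realized in $G$. Thus strongly minimal sets stay strongly minimal in $M^\prec$.

\section{Constructing enumerations}\label{sec:enum}

In this section ``definable'' refers to $M^\prec$.

\begin{defi}
Let $\mathcal Y$ be a $G$-invariant family of subsets of a $\emptyset$-definable set $E$. The \emph{reachable} sets form the smallest class which contains $\emptyset$, is closed under unions of increasing sequences, and contains $Y\cup\{e\}$ whenever $Y\in\mathcal Y$ is reachable and $e\in E$.

We call $\mathcal Y$ an \emph{enumeration system} if $E$ is reachable and the following holds: for every sequence $(Y_i,c_i)_{i<\omega}$ with $Y_i\in\mathcal Y$ and the $c_i$ in a fixed sort, there are $i<j$ and $g\in G$ with $gY_i\subseteq Y_j$ and $gc_i=c_j$.
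\end{defi}

We will show that enumeration systems always exist. We first prepare the two kinds of rank 1 sets.

A \emph{standard enumeration} of a pure set is any enumeration of type $\omega$. For $\mathbb P(V)$, fix an order on the field with $0$ first, and choose a basis $(v_t)_{t<\omega}$. Order vectors by their highest differing coordinate, and order points by their least non-zero vectors. The next lemma is the argument of \cite{AZ,Hr}.

\begin{lemma}\label{higman}
Let $(<_i)_{i<\omega}$ be standard enumerations of a modular geometry $J$, and let $U\subseteq J$ be finite. After passing to a subsequence, for all $i<j$ there is an increasing injection $(J,<_i)\to(J,<_j)$ which fixes $U$ and is linear in the projective case.
\end{lemma}
\begin{proof}
It is enough to find one pair $i<j$. For a pure set use Dickson's lemma. Otherwise write vectors representing $U$ in the $i$th basis, obtaining a finite word $w_i$ whose letters are columns of coordinates. Mark the last occurrence of each letter. By Higman's lemma there are $i<j$ such that $w_i,w_j$ use the same letters and $w_i$ embeds in $w_j$ by a map $\varphi$ preserving marks. Extend $\varphi$ increasingly beyond the ends of the words.

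Send the $t$th vector of the first basis to the $\varphi(t)$th vector of the second. If position $t$ is marked, add to this the basis vectors at all unmatched positions of $w_j$ carrying the same letter. These positions precede $\varphi(t)$, so the resulting linear map is increasing. It fixes the chosen vectors.
\end{proof}

For a finite set $S$ of points, let $S^*$ be its set of germs. Given $[n]=\{1,\dots,n\}$ with some marked elements, call a relation on $[n]$ \emph{simple} if it is quantifier-free definable from the order and the marks. A \emph{$d$-coding} of $S$ identifies $S^*$ with a simple subset of some $[n]^d$, using at most $d$ marks, so that the following are simple:
\begin{itemize}
\item the relation of belonging to the same point;
\item for each sheet, the set of germs of the points of $S$ in it;
\item for each oriented curve, its germs in $S^*$ and their order.
\end{itemize}
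A subset of $S$ is \emph{simple} if its set of germs is.

There is no bound on $n$. By adding coordinates and marks, we can code disjoint unions, products, lexicographic orders and boundedly many new constants, with a bounded increase of $d$. Also, the position of the elements of $S^*$ relative to any germ $\gamma$ becomes simple once we mark the code of the last element of $S^*$ not exceeding $\gamma$ on its curve.

\begin{lemma}\label{grid}
For every $d$ there is $d'$ with the following property. Let $a\in M^d$ and $A=\acl(a)$. Let $S$ be a $d$-coded set of points with bases in $A$, and let $T$ be any finite set of points of rank 1 over $A$. Then $S\cup T$ is contained in a $d'$-coded set $S'$ of points with bases in $A$, in which the simple subsets of $S$ remain simple.
\end{lemma}
\begin{proof}
Assume $T\cap S=\emptyset$, and orient the curves in $A$. The numbers of germs and curves in $A$, and of sheets over $A$, are bounded in terms of $d$. The germs of $S^*\cup(A\cap W)$ divide these curves into finitely many open \emph{cells}. Code a cell by its left endpoint, or by its curve if it has none. A \emph{slot} is a pair consisting of a cell and a number in $[N]$, where $N=|T^*|$. Order the slots on each curve lexicographically.

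For each sheet $\sigma$ over $A$ and each tuple $u$ of distinct slots having the order type of $\sigma$, choose a new point $y_{\sigma,u}\in\sigma$ whose germs lie in the cells of $u$. Arrange that the new germs in each cell are ordered first by slot number, and then lexicographically by the code of $(\sigma,u)$. This can be done one point at a time, by Proposition \ref{sheets}(1). Let $S''$ consist of $S$ and the new points. Its description uses only order comparisons between codes, so it is $d'$-coded with $d'$ independent of $n$ and $N$.

Number the germs of $T$ increasingly along each curve. This assigns to each $t\in T$ a tuple $u(t)$ of slots. The map $y_{\sigma(t),u(t)}\mapsto t$ preserves sheets and the order type over $S^*\cup(A\cap W)$. By Proposition \ref{hom}(3) it extends to some $g\in G_{\acl(AS)}$. Take $S'=gS''$.
\end{proof}

\begin{thm}\label{enum}
Every $\emptyset$-definable set of $M^\prec$ has an enumeration system.
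\end{thm}
\begin{proof}
Enumeration systems pass to $\emptyset$-definable subsets and images. They also pass to disjoint unions: use $\mathcal Y_1\cup\{E_1\cup Y:Y\in\mathcal Y_2\}$. By Corollary \ref{modular} and Lemma \ref{points}, we may therefore assume that $E$ is an $M$-type of tuples $(x_1,\dots,x_l)$ in which each $\tp(x_i/x_{<i})$ is algebraic, strongly minimal, or a rank 1 type of points.

A \emph{node} is an initial segment $s$ of an element of $E$. Let $[s]\subseteq E$ be the set of its extensions, and let $X_s$ be the set of possible next coordinates. The canonical geometries non-orthogonal to the strongly minimal $X_s$ fall into finitely many orbits. We use only these geometries.

A \emph{presentation of complexity $d$} of $Y\subseteq E$ consists of:
\begin{itemize}
\item a tuple $a\in M^d$, with $A=\acl(a)$;
\item at most $d$ distinct canonical geometries, definable over $a$ in $M$, each with a standard enumeration;
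\item a $d$-coded set $S$ of points with bases in $A$;
\item an expression $Y=R_0\cup R_1(F_1)\cup\dots\cup R_d(F_d)$. Here $R_0$ is an $a$-definable set and the other $R_k$ are $a$-definable relations. Each $F_k$ is a simple subset of $S$, or an initial segment of one of the geometries with last element in $A$.
\end{itemize}
Let $\mathcal Y_d$ be the family of sets with such a presentation.

\begin{claim}
Each $\mathcal Y_d$ satisfies the condition on sequences $(Y_i,c_i)$.
\end{claim}
\begin{claimproof}
Increasing $d$, we may assume that $c_i$ is definable over the tuple $a$ of the presentation, and that positions relative to $A\cap W$ are simple. Apply elements of $G$ and pass to a subsequence. We may then assume that $a$, $c_i$, the geometries, the $R_k$, the last elements of the initial segments, and the formulas defining all the simple relations do not depend on $i$.

Apply Lemma \ref{higman} to each geometry $J$, with $U=J\cap A$. By Dickson's lemma, there are $i<j$ for which there is also an increasing map $[n_i]\to[n_j]$ matching the marks. It induces an embedding $S_i\to S_j$, which is realized in $G_A$ by Proposition \ref{hom}(3). The injections of the geometries are elementary over $A$ by Fact \ref{geom}(2).

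Finite tuples from the different geometries and from $S$ are independent over $A$, by orthogonality and Lemma \ref{points}. Stable types over $A$ are stationary. So the union of our maps, restricted to the finite sets involved, is elementary. The geometries add no germs, so this union extends to some $g\in G$ fixing $A$. It maps each $F_k$ of the $i$th presentation into the $F_k$ of the $j$th. Hence $gY_i\subseteq Y_j$.
\end{claimproof}

\begin{claim}
For every $d$ there is $d'$ with the following property. Suppose $Y$ has a presentation of complexity $d$ over whose parameters a node $s$ of length less than $l$ is defined. Then each finite subset of $X_s$ is contained in a set $\{y_1,\dots,y_k\}\subseteq X_s$ such that, for each $j\leq k$, the set
\[Y\cup[sy_1]\cup\dots\cup[sy_{j-1}]\]
has a presentation of complexity $d'$ over whose parameters $sy_j$ is defined.
\end{claim}
\begin{claimproof}
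If $X_s$ is finite, name all its elements.

Suppose $X_s$ is strongly minimal, with canonical geometry $J$. Add $J$ to the presentation if it is missing, and let $z_0,z_1,\dots$ be its enumeration. Over boundedly many extra parameters there is a definable relation $R$ with each $R(z)$ finite and $R(J)=X_s$. List $X_s$ by listing $R(z_0),R(z_1),\dots$ in turn, omitting repetitions. Each initial segment of this list is the union of some $R(\{z_0,\dots,z_{t-1}\})$ and a subset of $R(z_t)$. So only boundedly many further parameters are needed.

Suppose $X_s$ consists of points. Apply Lemma \ref{grid} to the given points outside $A$, and take the finite set $X_s\cap(S'\cup A)$. Over boundedly many parameters, $X_s$ has a definable linear order: order and orient the relevant curves, and compare points by their first germs. List our finite set in this order. The predecessors of $y_j$ are the elements below $y_j$ in $X_s\cap S'$ and in the bounded set $X_s\cap A$. This has the required form once $y_j$ and $X_s\cap A$ are named.
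\end{claimproof}

Let $d_0$ be a complexity for the empty set, put $d_{i+1}=d_i'$, and let $\mathcal Y=\mathcal Y_{d_l}$. We show by downward induction on $i$ that if $Y$ is reachable and has a presentation of complexity $d_i$ over which a node $s$ of length $i$ is defined, then $Y\cup[s]$ is reachable.

For $i=l$ this is the definition. For $i<l$, apply the induction hypothesis $k$ times to a set given by the last claim. This shows that $Y\cup[sy_1]\cup\dots\cup[sy_k]$ is reachable. Then take the union along an increasing sequence of such sets exhausting $X_s$. The case $i=0$ says that $E$ is reachable.
\end{proof}

\section{Quasi-finite axiomatizability}\label{sec:qfa}

Let $B$ be a $\emptyset$-definable set of $M^\prec$, possibly spread over finitely many sorts, with the structure induced from $M^\prec$. Call $B$ \emph{good} if it has a finite language $L_B$, defining all its $\emptyset$-definable relations, in which its theory is axiomatized by one sentence and finitely many dimension schemes for geometries of $M$ contained in $B$. Adding or removing other sorts interpretable in the rest does not affect this.

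To prove that a set is good, we do two things. We find a finite language with the correct automorphism group. Then we find finitely many true sentences and schemes whose countable models are all isomorphic in that language. The sentences may mention finitely many auxiliary $\emptyset$-definable relations, since these can afterwards be replaced by their definitions. When we extend a good set $B$, the axioms always include those of $B$. So the $B$-part of a countable model can be identified with $B$.

\subsection{Finite and affine covers}

\begin{lemma}\label{internal}
Let $B$ be good and let $\pi\colon X\to E\subseteq B^k$ be a $\emptyset$-definable surjection. Suppose that, in $M^\prec$, each fibre $X_e$ is finite or strongly minimal, and $X_e\subseteq\dcl(Bx)$ for every $x\in X_e$. Then $B\cup X$ is good.
\end{lemma}
\begin{proof}
In this proof types are taken in $M^\prec$, ``elementary'' means elementary over $B$, and permutations preserve fibres. Write $X_Z=\pi^{-1}(Z)$, and fix an enumeration system $\mathcal Y$ for $E$.

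For $x\in X_e$, let $\mu(e,Z)\leq\omega$ be the number of realizations of $\tp(x/BX_Z)$. It does not depend on $x$. Either all elements of $X_e$ are algebraic over $BX_Z$, or they all have the same type by strong minimality. In both cases their types are isolated. Hence $B\cup X$ is atomic over each $B\cup X_Z$. So automorphisms of $B$, and elementary permutations of $X_Z$, extend to automorphisms of $B\cup X$.

Call $Y_0\subseteq Y$ a \emph{witness} for $(Y,e)$ if $\mu(e,Y_0)=\mu(e,Y)$. Finite witnesses exist. If $Y_0$ is a witness and $Y_0\subseteq U\subseteq Y$, then:
\begin{equation}\label{witness}
\text{a permutation elementary on $X_U$ and on $X_{Y_0\cup\{e\}}$ is elementary on $X_{U\cup\{e\}}$.}
\end{equation}
Indeed, we may assume it is the identity on $X_U$. It then preserves the type of $x\in X_e$ over $BX_{Y_0}$, hence over $BX_Y$.

\begin{claim}
There is $r\geq2$ such that each $(Y,e)\in\mathcal Y\times E$ has a witness of size less than $r$.
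\end{claim}
\begin{claimproof}
Otherwise take pairs $(Y_i,e_i)$ whose smallest witnesses have strictly increasing sizes. We may assume that $\mu(e_i,Y_i)$ is non-decreasing. Find $i<j$ and $g\in G$ with $gY_i\subseteq Y_j$ and $ge_i=e_j$. If $U$ is a smallest witness for $(Y_i,e_i)$, then
\[\mu(e_j,gU)=\mu(e_i,Y_i)\leq\mu(e_j,Y_j)\leq\mu(e_j,gU).\]
So $gU$ is a witness for $(Y_j,e_j)$, a contradiction.
\end{claimproof}

By isolation and $\omega$-categoricity, there are finite languages $L_2\subseteq L_3\subseteq\cdots$ containing $L_B$ and $\pi$ with the following property. The relations of $L_n$ have at most $n$ arguments in $X$ and, with parameters in $B$, determine the types of $n$-tuples from $X$ over $B$. Call a fibre-preserving bijection \emph{$n$-local} if it preserves these relations with parameters in $B$. A permutation is $n$-local exactly when it is elementary on any $n$ fibres.

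Say that $T'\supseteq T$ \emph{controls} $T$ if every $r$-local permutation of $X_{T'}$ is elementary on $X_T$.

\begin{claim}
Each finite subset $T$ of a reachable set $Z$ is controlled by a finite $T'\subseteq Z$. There is $K\geq2r$ such that we can take $|T'|\leq K$ whenever $Z\in\mathcal Y$ and $|T|\leq2r$.
\end{claim}
\begin{claimproof}
We use induction on reachability. Unions are clear. Let $Z=Y\cup\{e\}$, with a witness $Y_0$ of size less than $r$. If $U'\subseteq Y$ controls $(T\setminus\{e\})\cup Y_0$, then $U'\cup\{e\}$ controls $T$ by \eqref{witness}.

If there were no bound $K$, take pairs $(Z_i,T_i)$ for which the least size of $T_i'$ strictly increases. Some $g\in G$ has $gZ_i\subseteq Z_j$ and $gT_i=T_j$ with $i<j$. Then $gT_i'$ controls $T_j$, a contradiction.
\end{claimproof}

So $r$-local permutations of $X_Z$ are elementary for all reachable $Z$, including $Z=E$. Since automorphisms of $B$ lift, $L_r$ is a language for $B\cup X$.

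We next choose axioms ensuring that, in each countable model $N$, for every $T\subseteq E$ of size at most $K$ there is a $2r$-local bijection $g_T\colon X_T\to X^N_T$. Finitely many sentences suffice. Indeed, let $u$ consist of one element from each fibre over $T$. Then $X_T$ is the image of a set of tuples from $B$ under a $u$-definable function. The pullbacks of equality and of the $L_{2r}$-relations are definable over a tuple $b$ from $B$, because $\tp(u/B)$ is isolated. We require that for each $(T,b)$ of this type there is $u$ for which the same formula gives a surjection onto $X_T$ with the same pullbacks. There are finitely many orbits of $T$ to consider.

We show by induction that for each reachable $Z$ there is an $r$-local bijection $X_Z\to X_Z^N$.

Suppose that $f$ is such a bijection for a reachable $Y\in\mathcal Y$, and let $e\notin Y$. For $T\subseteq Y$ of size at most $2r$, take $T'$ as in the claim. Then $g_{T'}^{-1}f$ is elementary on $X_T$. Hence $f$ is $2r$-local. Let $Y_0$ be a witness for $(Y,e)$ of size less than $r$, and put $g=g_{Y_0\cup\{e\}}$. The map $g^{-1}f$ on $X_{Y_0}$ extends to an automorphism $\alpha$ over $B$. Extend $f$ by $g\alpha$ on $X_e$. Given $T\subseteq Y$ with $|T|<r$, put $U=T\cup Y_0$. The map $g_{U\cup\{e\}}^{-1}f$ is elementary on $X_U$ and on $X_{Y_0\cup\{e\}}$, hence on $X_{U\cup\{e\}}$ by \eqref{witness}. So the extension is $r$-local.

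Suppose finally that $Z_1\subseteq Z_2\subseteq\cdots$ are reachable, with $r$-local bijections $f_i$. The permutation $f_{i+1}^{-1}f_i$ of $X_{Z_i}$ is $r$-local, so it extends to an automorphism $\alpha$ over $B$. Replace $f_{i+1}$ by $f_{i+1}\alpha$, which extends $f_i$. Doing this successively, we can take the union.

The case $Z=E$ gives an $L_r$-isomorphism with $N$.
\end{proof}

\begin{cor}\label{fincover}
If $B$ is good and $B'\supseteq B$ is $\emptyset$-definable and algebraic over $B$ in $M^\prec$, then $B'$ is good.
\end{cor}
\begin{proof}
For some $k$, each element of $B'$ is algebraic over some $e\in B^k$. Let $X_e$ consist of the pairs $(e,u)$, where $u$ enumerates the elements of $B'$ algebraic over $e$. Apply Lemma \ref{internal}, noting that $B\cup X$ and $B'$ are bi-interpretable over $B$.
\end{proof}

\subsection{Adding a set of rank 1}

In the next two lemmas $B$ is good and $\emptyset$-definable in $M$, and the set $B'$ we construct is again $\emptyset$-definable in $M$.

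\begin{lemma}\label{addgeom}
If $J$ is a canonical geometry with base $e\subseteq\acl(B)$, there is a good $B'\supseteq B$ with $J\subseteq\acl(B')$.
\end{lemma}
\begin{proof}
Since $J$ is a complete type over $e$, we may assume $J\cap\acl(B)=\emptyset$. Choose a finite tuple $c$ from $e$ over which $J$ and a finite language for it are defined. By Corollary \ref{fincover}, we may assume that $B$ contains all conjugates $c'$ of $c$. Let $X$ be the union of the corresponding geometries $J_{c'}$.

Distinct geometries in this family are orthogonal. So $J$ contains no element algebraic over $B$ and the other geometries. By Fact \ref{geom}(2) and the remark after Proposition \ref{hom}, any family of automorphisms of the distinct geometries gives an automorphism of $B\cup X$ over $B$. In particular $B\cup X$ is atomic over $B$, and automorphisms of $B$ lift. It follows that $L_B$, membership in $J_{c'}$, and the basic relations of $J_{c'}$ with $c'$ as an argument form a language for $B\cup X$.

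The axioms say that the $J_{c'}$ cover $X$, and that each satisfies the sentence of Fact \ref{geom}(5) and is infinite. They also specify, according to $\tp(c'c'')$, whether $J_{c'}$ and $J_{c''}$ are disjoint or equal, and in the latter case how their relations are defined from each other. A countable model is isomorphic to $B\cup X$ over $B$, one geometry at a time.
\end{proof}

\begin{lemma}\label{addpoint}
If $x$ is a point with $e(x)\subseteq\acl(B)$, there is a good $B'\supseteq B$ with $x\in\acl(B')$.
\end{lemma}
\begin{proof}
Assume $x\notin\acl(B)$, and let $X$ be its orbit under $\Aut(M)$. Call the germs of points in $X$ \emph{new}, and call the curves carrying them \emph{relevant}. Germs in $\acl(B)$ on relevant curves are \emph{old}. Let $B_1$ consist of $B$, the sheets of $X$, the oriented relevant curves and the old germs. It is good by Corollary \ref{fincover}.

Let $B_2$ consist of $B_1$, $X$ and the new germs. Its language consists of $L_{B_1}$, the map $\sigma$, membership of a germ in a point or a curve, and $\prec$. We add the following axioms.
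\begin{enumerate}
\item Each new germ belongs to exactly one point and one curve. Each oriented relevant curve is a dense linear order without endpoints, extending the order on its old germs. Opposite orientations give opposite orders. If a curve has old germs, they are dense in it.
\item The germs of a point in a sheet $\sigma$ have the order type prescribed by $\sigma$ over the old germs in the base of $\sigma$.
\item Each box of that order type contains a point of $\sigma$.
\end{enumerate}
These hold in $B_2$ by Lemma \ref{density} and Proposition \ref{sheets}.

For closed $A\subseteq\acl(B)$, let $b_A$ be the finite set of elements of $B_1$ which lie in $A$ or are sheets over $A$. Given countable models $N,N'$ of the axioms, consider the maps
\[(g|b_A,\ \bar x\mapsto\bar x').\]
Here $g\in G$, and $\bar x,\bar x'$ are tuples of distinct points of $N,N'$ with $\sigma(x_i)\in b_A$ and $\sigma(x_i')=g\sigma(x_i)$. We require that the order of all the germs involved be preserved.

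These maps form a back-and-forth system. By the third axiom, we can add any point whose sheet lies in $b_A$. To enlarge $A$ to $A_1$, consider the old germs in $A_1\setminus A$ on curves in $A$. They occupy certain positions relative to the germs of $b_A$ and $\bar x$. By the first axiom, there are intervals in $N'$ with old endpoints in the corresponding positions. By Proposition \ref{hom}(2), we can change $g$ outside $b_A$ so that it sends these germs into those intervals. Curves outside $A$ carry no germ of $\bar x$, so they impose no condition. Hence $N\cong N'$.

When $N=N'=B_2$, all these maps are realized in $G$, by Proposition \ref{hom}(3). So our language has the correct automorphism group, and $B_2$ is good. Remove the sheets, which are interpretable in $X$, to obtain $B'$.
\end{proof}

\subsection{The axiomatization}

\begin{thm}\label{qfa}
Up to interdefinability, $M$ has a finite relational language in which its theory is axiomatized by one sentence and finitely many dimension schemes.
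\end{thm}
\begin{proof}
Let $B$ be good and $\emptyset$-definable in $M$, and let $y$ have rank 1 over a closed set $A\subseteq\acl(B)$. We can extend $B$ to another such set over which $y$ is algebraic:
\begin{itemize}
\item If $\tp(y/A)$ is unstable, use Lemmas \ref{points} and \ref{addpoint}.
\item If its geometry is modular, use Lemmas \ref{canonical} and \ref{addgeom}.
\item If its geometry is affine over $V$, first treat $\mathbb P(V)$ by the previous case. Then add $V$, the parameters defining the affine space, and their conjugates, by Corollary \ref{fincover}. Finally apply Lemma \ref{internal} to the family of affine spaces.
\end{itemize}
Start from a one-element set, and use Corollary \ref{modular} for each 1-type of $M$. After finitely many steps $M\subseteq\acl(B)$. By Corollary \ref{fincover}, we may assume that $B$ contains $M$, $W$ and the oriented curves.

It remains to remove $\prec$. Let $B_0$ be the set $B$ with the structure induced from $M$. It is bi-interpretable with $M$, and $B$ is interdefinable with $(B_0,\prec)$. Let $\theta$ be the sentence saying that $\prec$ gives each oriented curve a linear order without endpoints inducing its given order, with opposite orders for opposite orientations. The relations $\prec$ satisfying $\theta$ correspond exactly to choices of gaps. By Proposition \ref{hom}(1), the theory $\mathrm{Th}(B_0)\cup\{\theta\}$ is $\omega$-categorical and hence complete.

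Choose a finite language $L_0$ of relations of $B_0$ in which $\theta$ and the dimension schemes can be written, and such that $L_0\cup\{\prec\}$ is a language for $B$. An $L_0$-automorphism $f$ takes $\prec$ to another relation satisfying $\theta$. So some $h\in\Aut(B_0)$ makes $hf$ preserve $\prec$. Then $hf$ is an automorphism of $B$, and so $f\in\Aut(B_0)$. Thus $L_0$ is a language for $B_0$.

The theory of $B$ in $L_0\cup\{\prec\}$ is axiomatized by the schemes and one sentence. By compactness, this sentence follows from $\theta$ and a single $\psi\in\mathrm{Th}(B_0)$. We may assume $\psi$ says that the curves are dense linear or circular orders, with their two orientations. In a countable model of $\psi$ and the schemes, each circle has a gap. So the model expands to a model of $\theta$, and is therefore isomorphic to $B_0$. Translating back to $M$ finishes the proof.
\end{proof}

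The schemes cannot be dispensed with. The proof uses envelopes, as in \cite{CHL}.

\begin{thm}
In a finite relational language for $M$, the theory of $M$ is finitely axiomatizable if and only if $M^{eq}$ contains no strongly minimal set.
\end{thm}
\begin{proof}
If there is no such set, no schemes occur in Theorem \ref{qfa}. Otherwise fix a canonical geometry $J$ and an integer $n$. Let $N\subseteq M^{eq}$ be a maximal algebraically closed set meeting each conjugate of $J$ in dimension at most $n$.

We claim that each rank 1 type $q$ over a closed $A\subseteq N$ with $\rk(A)<n$ is realized in $N$. Suppose not, and let $y\models q$. By maximality, some conjugate $J'$ meets $\acl(Ny)$ in dimension greater than $n$. Take $z\in J'\setminus N$ and a closed $N_0$ with $A\subseteq N_0\subseteq N$ and $z\in\acl(N_0y)$. Then $z$ is interalgebraic with $y$ over $N_0$. By modularity and Lemma \ref{canonical}(1), $N_0$ contains the base of $J'$.

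Thus $q$ is stable and non-orthogonal to $J'$. By Lemma \ref{canonical}(2), the base of $J'$ is contained in $A$. By Fact \ref{geom}(2), adding $y$ raises the dimension in $J'$ by at most one. So $J'\cap N$ has dimension $n$, and contains some $z'\notin A$. If the geometry of $q$ is modular, $z'$ is interalgebraic over $A$ with a realization of $q$. If it is affine, $N_0$ contains a realization by Fact \ref{geom}(3). Either way we have a contradiction.

Fix $k$. By the claim and Corollary \ref{modular}, if $n$ is large then every 1-type over at most $k$ elements of $M\cap N$ is realized in $M\cap N$. So formulas with at most $k$ variables have the same meaning in $M\cap N$ as in $M$. For large $k$, the formulas interpreting a conjugate of $J$ then interpret in $M\cap N$ a subset of its intersection with $N$, which is finite. Thus every sentence of $\mathrm{Th}(M)$ has a model which is not elementarily equivalent to $M$.
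\end{proof}

\begin{cor}
Up to isomorphism and interdefinability, there are only countably many countable $\omega$-categorical dependent superrosy structures.
\end{cor}
\begin{proof}
By Theorem \ref{qfa}, each is determined by a finite language and finitely many formulas.
\end{proof}

\end{document}
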